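# A categorification of the two-variable Kauffman polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite-dimensional, triply graded link homology that categorifies the two-variable Kauffman polynomial. It specializes to $\mathfrak{so}(2N+2)$ homology for large $N$, and for knots it admits a spectral sequence to HOMFLY-PT homology. The first step is a proof of the Khovanov–Rozansky conjecture that their $SO(2N+2)$ complex is invariant under the third Reidemeister move.

## 1. Introduction

The Kauffman polynomial [Ka] of an oriented link $L$ with diagram $D$ is $F_L=a^{-\mathrm{wr}(D)}\Lambda(D)$. Here $\Lambda(\bigcirc)=1$, a positive kink multiplies $\Lambda$ by $a$, and
$$\Lambda(D_+)-\Lambda(D_-)=(q-q^{-1})\big(\Lambda(D_0)-\Lambda(D_\infty)\big).$$
The $0$-smoothing of a crossing is its oriented smoothing when the crossing is oriented positively.

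**Previous results.** Khovanov and Rozansky categorified the $\mathfrak{sl}(M)$ and HOMFLY-PT polynomials [KR1, KR2]. Rasmussen proved that the second theory is the large $M$ limit of the first [Ra]. For the Kauffman polynomial the situation was as follows.

- Gukov and Walcher [GW] conjectured a triply graded Kauffman homology, with differentials leading to orthogonal and to HOMFLY-PT homology. See also [NRZ].
- Khovanov and Rozansky [KR3] built a complex from the potential $xy^2+x^{2N+1}$, intended to categorify the specialization $a=q^{2N+1}$. They proved invariance under the first two Reidemeister moves and conjectured it for the third.
- Webster [We] categorified the Reshetikhin–Turaev invariants of each simple Lie algebra. This covers one-variable specializations of $F_L$ one at a time.
- Vaz and Wagner [VW, Problem 2] asked for a link homology categorifying the two-variable polynomial, proposing Jaeger's formula as a route. They obtained categorifications of one-variable specializations of the BMW algebra.

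To my knowledge, both the conjecture of [KR3] and the existence of a two-variable theory have remained open. We work over $\mathbb Q$.

**Theorem A.** *For every $N\ge1$, the Khovanov–Rozansky $SO(2N+2)$ complex of a tangle diagram is invariant up to homotopy under the third Reidemeister move. Hence it is an invariant of framed tangles.*

Let $\overline H_N$ be the resulting reduced link homology, defined in §5.

**Theorem B.** *Let $L$ be an oriented link with $\ell$ components, one of them distinguished. Each diagram of $L$ gives an explicit complex whose homology $\mathcal H(L)$, graded by $(a,q,t)$, has the following properties.*

1. *It is finite-dimensional, and its graded isomorphism type depends only on $L$.*
2. *Its Euler characteristic is $(1-q^2)^{\ell-1}F_L(a,q)$.*
3. *For all large $N$, setting $a=q^{2N+1}$ in the grading turns $\mathcal H(L)$ into $\overline H_N(L)$. For every $N\geq 1$ there is a spectral sequence from $\mathcal H(L)$ to $\overline H_N(L)$.*
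4. *If $L$ is a knot, there are spectral sequences from $\mathcal H(L)$ to a one-dimensional space and to the vector space underlying reduced HOMFLY-PT homology.*

We do not treat the symplectic and odd orthogonal differentials or the symmetry predicted in [GW]. Nor do we prove invariance of the intermediate pages of the spectral sequences, or compare $\overline H_N$ with Webster's homology.

**Method.** For Theorem A, we reduce the complex of a strand passing over a 4-valent vertex to three terms. The reduced complex is determined by data that do not depend on which side of the vertex the strand passes.

For Theorem B, we use a potential with indeterminate coefficients, as in equivariant $\mathfrak{sl}(M)$ homology [Kr]. We take the homology of the matrix factorizations first, and then set the coefficients to zero in the derived sense. A diagram involves only finitely many values of the potential, so a change of variables absorbs any term of high degree.

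## 2. The complex of a diagram

### Conventions

Degrees are monomials in $a$ and $q$, and $t$ records homological degree. Let $z=(x,y)$, with $\deg x=q^2$ and $\deg y=a/q$. Put
$$W(z)=xy^2+ry+f(x),$$
where $f$ is an odd polynomial. We use two settings.

- **Level $N$.** Here $r=0$ and $f=x^{2N+1}$. Degrees lie in the abelian group $G_N=\langle a,q\mid a^2=q^{4N+2}\rangle$. The *weight* of $a^iq^j$ is $(2N+1)i+j$. The weight is the grading of [KR3].
- **Generic of order $m$.** Here $f=\sum_{i=0}^m p_ix^{2i+1}$, and $r,p_0,\dots,p_m$ are indeterminates with $\deg r=aq$ and $\deg p_i=a^2q^{-4i-2}$. There is no relation between $a$ and $q$.

In both settings $W$ has degree $a^2$, and $W(-z)=-W(z)$.

A *factorization with legs* $1,\dots,2k$ is a free graded module over the polynomial ring in $z_1,\dots,z_{2k}$, with a parity grading and an odd operator $d$ of degree $a$ such that $d^2=\sum W(z_i)$. We write $gM$ for a degree shift, $\Pi M$ for the parity shift, and use sums of monomials for direct sums.

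The space of morphisms up to homotopy, of all degrees and both parities, is $\operatorname{Hom}(M,M')$. Its odd part of degree $a$ is $\operatorname{Ext}(M,M')$. The category HMF has the even, degree-preserving morphisms up to homotopy. Isomorphisms and splittings refer to HMF, and $\simeq$ denotes homotopy equivalence of complexes over HMF.

Disjoint union is tensor product. To *glue* legs $i$ and $j$, set $z_j=-z_i$ and regard $z_i$ as an internal variable. A factorization without legs has $d^2=0$, and we write $H$ for its homology.

For pairs $u=(u_1,u_2)$ and $g=(g_1,g_2)$, the Koszul factorization $\{u;g\}$ has odd basis $\theta_1,\theta_2$ and even basis $1,\theta_1\theta_2$. Its differential is $\left(\begin{smallmatrix}u_1&u_2\\-g_2&g_1\end{smallmatrix}\right)$ from odd to even, and the adjugate matrix from even to odd. We take $\deg\theta_1=q^2/a$ and $\deg\theta_2=1/q$. The *arc* is
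$$I(z,z')=\Big\{z+z';\ \Big(y^2+\frac{f(x)+f(x')}{x+x'},\ x'(y'-y)+r\Big)\Big\}.$$

We use the following standard facts [KR1, KR3].

- Koszul factorizations of the same potential, built on regular sequences generating the same ideal, are isomorphic.
- Gluing an arc to a leg is naturally isomorphic to the identity functor.
- Partial derivatives of the potential act null-homotopically. So do the entries of a Koszul factorization.
- At level $N$, the objects isomorphic to factorizations of finite rank form a Krull–Schmidt category.

A circle is the Koszul complex of the regular sequence $\partial_xW,\partial_yW$. Its homology is therefore even and equals $(q/a)J$, where $J$ is the Jacobi ring. At level $N$, the ring $J$ has basis $1,x,\dots,x^{2N},y$.

### The crossing

Number the legs of a crossing cyclically so that its $0$-smoothing is $(14)(23)$. Let $A,B,C$ be the pairs of arcs $(12)(34)$, $(13)(24)$, $(14)(23)$. Put
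$$u=z_1+z_2,\qquad v=-(z_1+z_3),\qquad w=z_2+z_3,$$
$$s=\frac{f(x_1)+f(x_2)+f(x_3)-f(x_1+x_2+x_3)}{u_1v_1w_1},\qquad u*v=(u_2v_2+su_1v_1,\ u_1v_2+u_2v_1).$$
Since $f$ is odd, $s$ is a polynomial. Subtracting the potential of $I_0=I(z_1+z_2+z_3,z_4)$ from $\sum W(z_i)$ leaves
$$W'=u_1v_2w_2+u_2v_1w_2+u_2v_2w_1+su_1v_1w_1.$$
We may thus identify $A,B,C$ with the tensor products of $I_0$ with $\{u;v*w\}$, $\{v;u*w\}$, $\{w;u*v\}$. Let $M_u,M_v,M_w$ be the odd-to-even matrices of these three factors. Define
$$S_w=\begin{pmatrix}0&1\\w_2^2-sw_1^2&0\end{pmatrix},\quad L_w=\begin{pmatrix}-w_2&sw_1\\-w_1&w_2\end{pmatrix},\quad H_0=\begin{pmatrix}sw_1&0\\-w_2&0\end{pmatrix},\quad H_1=\begin{pmatrix}0&0\\u_2&su_1\end{pmatrix},$$
and define $S_u,L_u$ likewise. Multiplying out gives
$$S_wM_u=M_vL_w,\qquad S_uM_v=M_wL_u,\qquad S_uS_w+M_wH_0+H_1M_u^{\rm adj}=0.$$
Hence $(S_w,L_w):A\to B$ and $(S_u,L_u):B\to C$ are even morphisms of degree $a/q$, and the matrices
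$$\begin{pmatrix}M_u&0&0\\L_w&-M_v^{\rm adj}&0\\H_1&S_u&M_w\end{pmatrix},\qquad
\begin{pmatrix}M_u^{\rm adj}&0&0\\S_w&-M_v&0\\H_0&L_u&M_w^{\rm adj}\end{pmatrix}\tag{1}$$
form a factorization of $W'$. Its tensor product with $I_0$ is the *vertex* $X=X(1,2,3,4)$. It has subobject $qC$, middle subquotient $\Pi B$, and quotient $q^{-1}A$.

The complex of the crossing is
$$qC\longrightarrow X\longrightarrow q^{-1}A,\tag{2}$$
in homological degrees $-1,0,1$. Gluing crossings and arcs gives the complex $[\![D]\!]$ of a tangle diagram.

At level $N$, this is the construction of [KR3], up to overall grading and mirror conventions. Lemma 2 will show that the particular formulas in (1) do not matter.

**Lemma 1.** *Interchanging legs $1$ and $3$ does not change the isomorphism class of $X$.*

*Proof.* This interchange swaps $u$ and $w$, and fixes $v$, $s$ and $I_0$. Cancel the two entries $1$ in (1) by Gaussian elimination. The first matrix becomes
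$$\begin{pmatrix}u_1&u_2&0&0\\-w_2&sw_1&-v_2w_1&-v_2w_2\\-w_1&w_2&v_1w_1&v_1w_2\\u_2&su_1&-(u*v)_2&(u*v)_1\end{pmatrix},$$
and it determines the second. Add $v_1$ times column 1 to column 3, and subtract $v_1$ times column 2 from column 4. Negate columns 1 and 4. Swap rows 1 and 3, and rows 2 and 4. The result is the same matrix with $u$ and $w$ interchanged. ∎

## 3. Local computations

Throughout §§3–4 we work at level $N$. Put $[2]=q+q^{-1}$ and
$$\begin{aligned}
\delta&=1+a^{-1}(q+q^3+\dots+q^{4N+1}),\\
\mu&=[2]+a^{-1}(q^2+q^4+\dots+q^{4N}),\\
\kappa&=1+a^{-1}(q^3+q^5+\dots+q^{4N-1}).
\end{aligned}$$
A circle has graded dimension $\delta$. The terms of lowest weight in $\delta,\mu,\kappa$ are $q/a$, $q^2/a$, $q^3/a$. When $N=1$, each of $\mu$ and $\kappa$ has a second term of that weight, but it has a different degree in $G_1$.

A *monad* is a factorization $Q$ with subfactorizations $E\subset Z\subset Q$ that are direct summands as modules. Put $V=Z/E$ and $F=Q/Z$. We regard the monad as the complex $E\to Q\to F$ in degrees $-1,0,1$. It has extension classes $\alpha\in\operatorname{Ext}(F,V)$ and $\beta\in\operatorname{Ext}(V,E)$.

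**Lemma 2.** *Suppose $\operatorname{Ext}(F,E)=0$.*

*(a) Classes $\alpha,\beta$ come from a monad if and only if $\beta\alpha=0$. The isomorphism class of $(E,V,F,\alpha,\beta)$ determines the monad as a complex over HMF, up to isomorphism.*

*(b) Suppose $E\cong E_1\oplus E_2$ and $F\cong F_1\oplus F_2$, with $\beta=(\beta_1,0)$ and $\alpha=(\alpha_1,0)$. Then the monad is the direct sum of the monad of $(\alpha_1,\beta_1)$ and the contractible complexes $E_2\to E_2\to0$ and $0\to F_2\to F_2$.*

*Proof.* The differential of $Q$ is block triangular. The condition on $d^2$ says that $\alpha$ and $\beta$ are closed and that the corner block is a null-homotopy of $-\beta\alpha$. This proves the existence statement.

Given isomorphic data for two monads, form a triangular map with the three equivalences on the diagonal and the two compatibility homotopies next to it. Its commutator with $d$ is a cocycle representing an element of $\operatorname{Ext}(F,E)=0$. A suitable corner block therefore makes the map closed. It is an equivalence by the five lemma. Part (b) follows from (a). ∎

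Let $M^*$ be the dual of a finite-rank model of $M$, followed by the substitution $z_i\mapsto-z_i$. Then $I^*\cong(a/q)I$. So for distinct $P,P'\in\{A,B,C\}$, the space $\operatorname{Hom}(P,P')$ is even, of dimension $(a/q)^2\delta$. Its part of degree $a/q$ is one-dimensional. We call the nonzero elements of this part *saddles*.

The two maps used in (1) are saddles, because they have an entry $1$ while the differentials of $A,B,C$ have no constant terms. By Lemma 2, the complex (2) depends only on the ordered triple $(A,B,C)$. By Lemma 1, $X$ then has full dihedral symmetry.

A *graph* is any gluing of arcs and vertices, planar or not. We write $\Gamma\cup M$ for the result of gluing equally numbered legs. The next lemma is a graded instance of the adjunctions of [CM].

**Lemma 3.** *A graph $\Gamma$ with $2k$ legs is isomorphic to a factorization of finite rank, and $\Gamma^*\cong(a/q)^k\Gamma$. Consequently, naturally in $M$,*
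$$\operatorname{Hom}(\Gamma,M)\cong(a/q)^kH(\Gamma\cup M).$$

*Proof.* A graph is an iterated extension of shifted unions of arcs and circles. This gives finiteness. The dual of (2) is a monad whose classes are saddles, so $X^*\cong(a/q)^2X$ by Lemmas 1 and 2.

Let $P$ be a finite-rank model of a graph, and let $P_0$ result from gluing two legs, with internal variable $z$. It remains to show $(P_0)^*\cong(q/a)(P^*)_0$.

The finite-rank factorization $\overline P=P_0\otimes_{\mathbb Q[z]}J$ is equivalent to the tensor product of $P_0$ with the Koszul complex of $\partial_xW,\partial_yW$ (see [DM]). These elements act null-homotopically, so
$$\overline P\cong\omega P_0,\qquad \omega=(1+\Pi a/q^2)(1+\Pi q).$$
The algebra $J$ is Frobenius with socle in degree $(a/q)^2$, so $\overline P^{\,*}\cong(q/a)^2\overline{P^*}$. The dual of $\omega$ is $(q/a)\omega$. Hence $\omega(P_0)^*\cong\omega(q/a)(P^*)_0$. By the Krull–Schmidt property we may cancel $\omega$, since $a/q^2$ and $q$ have nonzero weight. ∎

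**Lemma 4.** *Let $P,P'\in\{A,B,C\}$ be distinct, and glue the two ends of an arc of $P$. Then a saddle $P\to P'$ becomes split surjective, and a saddle $P'\to P$ becomes split injective.*

*Proof.* After renumbering the legs, it suffices to treat $A\to B$ with $u=0$ and $B\to C$ with $w=0$. Omit the common factor $I_0$. In both cases $B$ becomes $\{v;0\}$, which is equivalent to a free module of rank one, generated by $1$, over the remaining leg variables.

If $u=0$, then $\theta_1\theta_2\in A$ is a cycle and maps to $1$. This gives a section.

If $w=0$, then $u*v=\nabla W(z_2)-\nabla W(z_1)$. Taking the coefficient of $\theta_1\theta_2$ is a chain map from $C$ to $\mathbb Q[z_1,z_2]/(u*v)$. This is a free $\mathbb Q[z_1]$-module with fibre $J$ at $z_1=0$. The generator of $B$ maps to $u_2^2-su_1^2$. Its value in the fibre is $y^2-(2N+1)x^{2N}=2y^2\ne0$, so it belongs to a homogeneous basis. This gives a retraction. ∎

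The Reidemeister invariance in the next two lemmas is due to [KR3]. We reprove it because we need the accompanying splittings.

**Lemma 5.**

*(a) Glue two adjacent legs of (2). Then $X$ becomes $\mu I$. If the circle appears in $A$, the complex is equivalent to $a^{-1}tI$ and its first map is split injective. If the circle appears in $C$, the complex is equivalent to $at^{-1}I$ and its second map is split surjective.*

*(b) Glue leg $1$ of $X$ to leg $3$, and leg $2$ to leg $4$. The homology is odd, of dimension $\delta\kappa$.*

*(c) All Hom spaces among $A,C,X$ are even. The Hom spaces between $X$ and $A$ or $C$, in either direction, vanish in weights below $1$ and are one-dimensional in degree $q$.*

*Proof.* (a) In the first case $E=qI$, $V=\Pi I$ and $F=q^{-1}\delta I$, so $\operatorname{Ext}(F,E)=0$. By Lemma 4, $\alpha$ is invertible on a summand $a^{-1}I$ and zero on a complement. Hence $\beta=0$. Lemma 2 gives the claims, since $q+q^{-1}\delta-a^{-1}=\mu$. In the second case $\beta$ is an isomorphism onto a summand $aI$, so $\alpha=0$, and the same argument applies.

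(b) The closures of $A,B,C$ have dimensions $\delta,\delta^2,\delta$. By Lemma 4 the first saddle is injective and the second is surjective. What survives lies in $\Pi B$ and has dimension $\delta^2-(a/q+q/a)\delta=\delta\kappa$.

(c) By Lemma 3 and (a), the Hom spaces between $X$ and $A$ or $C$ are even, of dimension $(a/q)^2\mu\delta$. By (b), $\operatorname{Hom}(X,\Pi B)$ is even. The filtration of $X$ then shows that $\operatorname{Hom}(X,X)$ is even. ∎

### Two consecutive crossings

Suppose a strand passes over two consecutive crossings, and fix a face adjacent to the edge between them. At each crossing, let $\mathsf o$ be the smoothing that opens this face, and let $\mathsf c$ be the other smoothing. Let $\mathsf x$ be the vertex and $\mathsf b$ the pairing of opposite legs.

In a suitable order, the two crossing complexes are
$$q\mathsf c\to\mathsf x\to q^{-1}\mathsf o,\qquad q\mathsf o\to\mathsf x\to q^{-1}\mathsf c.$$
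Their tensor product $M$ is
$$q^2(\mathsf{co})\to q(\mathsf{cx})\oplus q(\mathsf{xo})\to(\mathsf{cc})\oplus(\mathsf{xx})\oplus(\mathsf{oo})\to q^{-1}(\mathsf{xc})\oplus q^{-1}(\mathsf{ox})\to q^{-2}(\mathsf{oc}).$$
As a complex of modules, $M$ is split, and its only homology is $V=(\mathsf{bb})$ in degree $0$. It therefore gives a monad $E\to M^0\to F$, with $E=M^{-1}/M^{-2}$ and $F=\ker(M^1\to M^2)$.

Suppose that $q^2(\mathsf{co})\to q(\mathsf{cx})$ and $q^{-1}(\mathsf{xc})\to q^{-2}(\mathsf{oc})$ split in HMF, with complements $E'$ and $F'$. Then $M$ is homotopy equivalent to this monad, and
$$E\cong q(\mathsf{xo})\oplus E',\qquad F\cong q^{-1}(\mathsf{ox})\oplus F'.\tag{3}$$

**Lemma 6.** *The complex $[\![D]\!]$ is invariant under the second Reidemeister move. Moreover, with repeated labels glued,*
$$X(1,2,i,j)\,X(j,i,3,4)\cong[2]X(1,2,3,4)\oplus\kappa I(1,2)I(3,4).\tag{4}$$
*At either vertex of this bigon, the inclusion $q\mathsf o\to\mathsf x$ is split injective and the projection $\mathsf x\to q^{-1}\mathsf o$ is split surjective.*

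*Proof.* Take the face above to be a bigon. Put $A=I(1,2)I(3,4)$ and $C=I(1,4)I(2,3)$. Lemma 5(a) provides the splittings needed for (3), and gives
$$E\cong qX\oplus(q\mu-q^2)A,\qquad V\cong C,\qquad F\cong q^{-1}X\oplus(q^{-1}\mu-q^{-2})A.$$
By Lemma 5(c), all Ext groups between these objects vanish. Lemma 2 gives $M\simeq C$, which is the Reidemeister move.

It also gives $M^0\cong E\oplus C\oplus F$. Cancel $(\mathsf{cc})=\delta A$ and $(\mathsf{oo})=C$. Since $[2]\mu-q^2-q^{-2}-\delta=\kappa$, we obtain (4).

Finally, $q(\mathsf{xo})\to M^0$ is split injective and has no component in $(\mathsf{cc})$. A retraction vanishes on $(\mathsf{oo})$ by Lemma 5(c). Hence $q(\mathsf{xo})\to(\mathsf{xx})$ is split injective. Reversing arrows proves the statement for the projection. ∎

It follows that *a closed planar graph with at most four vertices has even homology*. Indeed, a connected one with $1\le n\le4$ vertices has $n+2$ faces with $4n<3(n+2)$ sides in total. So it has a loop or a bigon, which Lemma 5(a) or (4) removes.

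## 4. The third Reidemeister move

**Proposition 7.** *Sliding a strand over a vertex does not change the complex up to homotopy.*

*Proof.* Number the six legs cyclically. Let the strand run from $1$ to $4$ through crossings with legs $(1,2,i,j)$ and $(3,4,k,i)$, and let the vertex be $X(5,6,j,k)$. Use the notation above for the triangular face. After reversing the numbering if necessary, the crossings are in the order used there. Put
$$\begin{aligned}
V&=(\mathsf{bb})=I(1,4)X(2,3,5,6),& U&=I(1,2)I(3,4)I(5,6),\\
Y&=(\mathsf{xo})=X(1,2,3,j)X(5,6,j,4),& Z&=(\mathsf{co})=I(1,2)X(3,4,5,6),\\
Y'&=(\mathsf{ox})=X(2,3,4,k)X(5,6,1,k),& Z'&=(\mathsf{oc})=I(3,4)X(1,2,5,6).
\end{aligned}$$
The graphs $(\mathsf{cx})$ and $(\mathsf{xc})$ contain bigons, so Lemma 6 provides the splittings needed for (3). Thus $M$ is equivalent to a monad with middle subquotient $V$ and
$$E\cong qY\oplus Z\oplus q\kappa U,\qquad F\cong q^{-1}Y'\oplus Z'\oplus q^{-1}\kappa U.$$
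All these summands are planar with at most two vertices. Hence $\operatorname{Ext}(F,E)=0$, by Lemma 3 and the observation ending §3. We now determine $\beta$.

*Step 1: $\operatorname{Ext}(V,q\kappa U)=0$, and $\operatorname{Ext}(V,qY)$ is one-dimensional.*

The graph $V\cup U$ is a vertex with two planar loops, so its homology is even. In $V\cup Y$, apply (4) to the bigon with edges $5,6$, and then to the bigon with edges $2,3$. We obtain $[2]^2$ copies of the graph of Lemma 5(b), together with graphs of even homology. The odd part of $\operatorname{Hom}(V,Y)$ therefore has dimension $(a/q)^3[2]^2\delta\kappa$. The coefficient of $a/q$ in this expression is $1$.

*Step 2: some morphism $g:qY\to Z$ induces a surjection $\operatorname{Ext}(V,qY)\to\operatorname{Ext}(V,Z)$.*

By Lemma 1, the vertex $X(1,2,3,j)$ also has a filtration with quotient $q^{-1}I(1,2)I(3,j)$. Let $g$ be induced by that projection. In $V\cup Y$, this smoothing opens the bigon with edges $2,3$. So $V\cup g$ is split surjective by Lemma 6, and the claim follows from Lemma 3.

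*Step 3: the component $\beta_Y\in\operatorname{Ext}(V,qY)$ of $\beta$ is nonzero.*

Consider the projection $\pi:E\to\overline Y=q(\mathsf{xo})/q^2(\mathsf{co})$. It kills the image of $q(\mathsf{cx})$, and hence kills $E'=Z\oplus q\kappa U$. So it suffices to prove $\pi\beta\ne0$.

There is an exact sequence
$$0\to q\Pi(\mathsf{bo})\to\overline Y\to(\mathsf{oo})\to0.$$
By the Leibniz rule, $\beta$ is represented by $(\beta_1\otimes1,\pm1\otimes\beta_2):V\to q(\mathsf{cx})\oplus q(\mathsf{xo})$, where $\beta_1,\beta_2$ are the classes of the two crossings. Thus $\pi\beta$ is, up to sign, the image of the saddle $(\mathsf{bb})\to(\mathsf{bo})$ under
$$\operatorname{Ext}(V,q\Pi(\mathsf{bo}))\longrightarrow\operatorname{Ext}(V,\overline Y).\tag{5}$$
This saddle is nonzero: after gluing leg $1$ to leg $4$, it becomes a split surjection onto a vertex, by Lemma 4. The kernel of (5) comes from degree-preserving morphisms $V\to(\mathsf{oo})$. But $\operatorname{Hom}(V,(\mathsf{oo}))$ has dimension $(a/q)^3\mu^2\delta$, which lies in weights at least $2$. So (5) is injective, and $\pi\beta\neq0$.

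By Steps 1–3, $\beta=(\beta_Y,\lambda g\beta_Y,0)$ for some scalar $\lambda$. An automorphism of $E$ turns this into $(\beta_Y,0,0)$.

*Step 4: the class $\alpha$.*

Duality and the reflection $1\leftrightarrow4$, $2\leftrightarrow3$, $5\leftrightarrow6$ carry Steps 1 and 2 to the corresponding statements for $F$.

For Step 3, restrict $\alpha$ to the kernel of $q^{-1}(\mathsf{ox})\to q^{-2}(\mathsf{oc})$. This kernel has subobject $(\mathsf{oo})$ and quotient $q^{-1}\Pi(\mathsf{ob})$. The restriction is the pullback of the saddle $(\mathsf{ob})\to(\mathsf{bb})$. That saddle becomes split injective after gluing $1$ to $4$, so it is nonzero. Its pullback is nonzero because there are no nonzero degree-preserving morphisms $(\mathsf{oo})\to V$. Hence an automorphism of $F$ turns $\alpha$ into $(\alpha_{Y'},0,0)$ with $\alpha_{Y'}\ne0$.

*Conclusion.* By Lemma 2, $M$ is homotopy equivalent to a monad on
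$$(qY,\ V,\ q^{-1}Y')$$
whose two classes are nonzero. Both Ext groups are one-dimensional, so there is only one such monad up to isomorphism.

The diagram with the strand on the other side of the vertex is obtained by the half-turn that adds $3$ to each leg number modulo $6$. This half-turn preserves each of $Y$, $V$ and $Y'$. The two complexes are therefore equivalent. ∎

**Proof of Theorem A.** For an object or complex $T$ with four legs, let $\Phi(T)$ and $\Phi'(T)$ be the complexes with a strand passing over on the two sides of $T$. Each is obtained from $T\sqcup I$ by attaching a two-crossing braid. Attaching a braid is an invertible functor by Lemma 6. Let $\Psi$ attach the braid of $\Phi$ followed by the inverse of the braid of $\Phi'$.

We have $\Psi(T\sqcup I)\simeq T\sqcup I$ for $T=A,C$ by Lemma 6, and for $T=X$ by Proposition 7. Now let $T$ be the crossing (2). Then $\Psi(T\sqcup I)$ is the total complex of three columns, each equivalent to a single object in degree zero. Gaussian elimination in the columns reduces it to
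$$qC\sqcup I\longrightarrow X\sqcup I\longrightarrow q^{-1}A\sqcup I,$$
whose maps are the images under $\Psi$ of the original maps. They are nonzero because $\Psi$ is an equivalence. Adding an arc tensors Hom spaces with $J$, so by Lemma 5(c) each map lies in a one-dimensional space. After rescaling, this complex is $T\sqcup I$. Hence $\Phi(T)\simeq\Phi'(T)$, which is the third Reidemeister move. ∎

**Corollary 8.** *A planar graph with two legs is a direct sum of degree shifts of $I$. Hence the homology of a closed planar graph is even, and is free over the Jacobi ring of any edge. If a two-legged diagram $T$ has $c$ crossings and closure $D$, then the class of $[\![T]\!]$ in the split Grothendieck group is $(-1)^c\Lambda(D)[I]$.*

*Proof.* The negative of the class of (2) is $q[C]+q^{-1}[A]-[X]$. By Lemma 1, the classes of diagrams, with the sign $(-1)^c$, satisfy the Kauffman skein relation. They satisfy the remaining relations for $\Lambda$ by Lemmas 5 and 6 and Theorem A. The usual reduction to descending diagrams gives the last assertion.

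Solving for $[X]$ expresses the class of any planar graph through classes of diagrams. So a two-legged graph has class in $\mathbb Z[G_N]\cdot[I]$. The first assertion now follows from the Krull–Schmidt property. For the second, cut the graph at the given edge, viewing it on the sphere. ∎

## 5. The triply graded theory

Fix an oriented link diagram $D$, inserting arcs so that no piece is glued to itself. An *edge* is a glued pair of legs. Mark an edge on each component, with variables $(\bar x_j,\bar y_j)$, where $j=1$ is the distinguished component.

Apply $H$ to each term of $[\![D]\!]$ and shift by $(a/q)(t/a)^{\mathrm{wr}(D)}$. Call the resulting complex $\mathbf C_N$ at level $N$, and $\mathbf C^{(m)}$ in the generic setting. The latter is a bounded complex of finitely generated bigraded modules over
$$R=\mathbb Q[\text{edge variables},\,r,p_0,\dots,p_m].$$

Write $K(g_1,\dots,g_k)$ for the ordinary Koszul complex, in homological degrees $-k,\dots,0$. Let $n$ be the number of edges plus the number of crossings of $D$.

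**Definition.** For $N\ge 1$ and $m\ge n$, put
$$\overline H_N(D)=H\big(K(\bar x_2,\dots,\bar x_\ell)\otimes\mathbf C_N/(\bar x_1,\bar y_1)\big),$$
$$\mathcal H(D)=H\big(K(\bar x_1,\dots,\bar x_\ell,\ \bar y_1,\ p_1,\dots,p_m)\otimes_R\mathbf C^{(m)}\big).$$

Lemma 10 shows that $\mathcal H(D)$ does not depend on $m$. We also need deformations of its complex. For $\xi,\eta\in\mathbb Q$ and $h=\sum_{i\le m}h_iT^{2i+1}\in\mathbb Q[T]$, put
$$\mathbf K_m(\xi,\eta;h)=K(\bar x_1-\xi,\dots,\bar x_\ell-\xi,\ \bar y_1-\eta,\ p_1-h_1,\dots,p_m-h_m)\otimes_R\mathbf C^{(m)}.$$

**Lemma 9.** *In either setting, the coordinates of $z_1+z_3$ and $z_2+z_4$ act null-homotopically on the complex (2).*

*Proof.* The coordinates of $\sum z_i$ are null-homotopic on $I_0$. So it suffices to treat a coordinate $\zeta$ of $z_1+z_3$. Write (2) as a monad $E\xrightarrow{\iota}Q\xrightarrow{\pi}F$, with $Z=\ker\pi$.

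Choose a null-homotopy $\nu$ of $\zeta$ on $V=\Pi B$, and extend it by zero to $Q$. Then $\varphi=\zeta-[d,\nu]$ is closed and triangular, with diagonal $(\zeta,0,\zeta)$. In particular $\varphi(Z)\subset E$.

The obstruction to extending $\varphi|_Z$ to a closed map $k_0:Q\to E$ lies in $\operatorname{Ext}(F,E)$. This group vanishes in both settings, because a circle has even homology. Then $\varphi-\iota k_0$ vanishes on $Z$, so it equals $k_1\pi$ for a closed map $k_1:F\to Q$. We have $k_0\iota=\zeta$, $\pi k_1=\zeta$ and $\iota k_0+k_1\pi=\varphi$. Since $\varphi=\zeta$ in HMF, this is the required homotopy. ∎

Thus the variables of any two edges on one component act homotopically, up to sign. We will repeatedly use that homotopic maps have isomorphic cones:

> $(*)$ If $g-g'$ acts null-homotopically on a complex $\mathbf C$ of modules, then $K(g)\otimes\mathbf C\cong K(g')\otimes\mathbf C$.

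In particular, the marks $2,\dots,\ell$ can be moved freely along their components. Any two diagrams of $L$ are related by isotopies of the sphere and Reidemeister moves away from the first mark. The equivalences of §§3–4 are linear over the variables outside the move. Therefore **$\overline H_N(D)$ is an invariant of $L$**. It is finite-dimensional, and by Corollary 8 its Euler characteristic is the image of $(1-q^2)^{\ell-1}F_L$ in $\mathbb Z[G_N]$.

**Lemma 10 (stabilization).** *For $m\ge n$ and $\lambda\in\mathbb Q$,*
$$H\mathbf K_m\big(\xi,\eta;\lambda T(T^2-\xi^2)^m\big)\cong H\mathbf K_{m-1}(\xi,\eta;0).$$
*When $\xi=\eta=0$, this isomorphism preserves all three gradings if $\lambda=0$, and preserves the $G_m$-grading and homological grading if $\lambda=1$.*

*Proof.* The formulas of §2 involve $f$ only through its values at $n$ linear forms: the $x$-variable of each edge, and $x_1+x_2+x_3$ at each crossing. Their denominators are nonzero because no piece is glued to itself. List these forms, with repetitions, as $l_1,\dots,l_m$, and write
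$$P(T)=T\prod_{j=1}^m(T^2-l_j^2)=T^{2m+1}+\sum_{i<m}c_iT^{2i+1}.$$
Then $f$ has the same values at all $\pm l_j$ as
$$f-p_mP=\sum_{i<m}p_i'T^{2i+1},\qquad p_i'=p_i-c_ip_m.$$
Passing from $p_i$ to $p_i'$ is a homogeneous change of coordinates on $R$ that fixes the edge variables. In the new coordinates, every matrix in $[\![D]\!]$ is the matrix for the generic potential of order $m-1$. Hence
$$\mathbf C^{(m)}=\mathbf C^{(m-1)}\otimes\mathbb Q[p_m],\tag{6}$$
with $p_i'$ as the parameters of $\mathbf C^{(m-1)}$.

By Lemma 9, each $l_j$ acts homotopically to one of the $\pm\bar x_k$. So each $l_j^2-\xi^2$ is null-homotopic on
$$K(\bar x_1-\xi,\dots,\bar x_\ell-\xi,\ p_m-\lambda)\otimes\mathbf C^{(m)}.$$
The same therefore holds for $c_ip_m-h_i$, where $h=\lambda T(T^2-\xi^2)^m$. By $(*)$, we may replace $p_i-h_i$ by $p_i'$ in $\mathbf K_m$ for $1\le i<m$. By (6), the resulting complex is the tensor product over $\mathbb Q$ of $\mathbf K_{m-1}(\xi,\eta;0)$ with
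$$\mathbb Q[p_m]\xrightarrow{\,p_m-\lambda\,}\mathbb Q[p_m].$$
This last complex resolves $\mathbb Q$. In the stated cases every step is homogeneous. ∎

**Lemma 11 (specialization).** *For $1\le N\le m$, there is an isomorphism $H\mathbf K_m(0,0;T^{2N+1})\cong\overline H_N(D)$ preserving the $G_N$-grading and the homological grading.*

*Proof.* Let $Q_0$ be the generic factorization of a planar graph occurring in $[\![D]\!]$. Let $\pi_1,\dots,\pi_{m+2}$ be the elements $r$, $p_N-1$, and $p_i$ for $i\ne N$. Put $Q_j=Q_0/(\pi_1,\dots,\pi_j)$. Then $Q_{m+2}$ is the level $N$ factorization, so its homology is even by Corollary 8.

Localize at a maximal ideal of $R$ containing all the $\pi_j$. Suppose $H(Q_j)$ is even, and consider the long exact sequence of
$$0\to Q_{j-1}\xrightarrow{\pi_j}Q_{j-1}\to Q_j\to0.$$
It shows that $\pi_j$ is surjective on $H^{\rm odd}(Q_{j-1})$. This module is finitely generated, so it vanishes by Nakayama's lemma. The sequence then shows that $\pi_j$ is injective on $H(Q_{j-1})$, with cokernel $H(Q_j)$. By descending induction, the natural map
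$$K(\pi_1,\dots,\pi_{m+2})\otimes H(Q_0)\longrightarrow H(Q_{m+2})\tag{7}$$
is a quasi-isomorphism at this maximal ideal. At all other maximal ideals both sides are acyclic. So (7) is a quasi-isomorphism.

The module $H(Q_0)$ is a module over the generic Jacobi ring $J^{(m)}$ of the first marked edge. The relations $\partial_xW=\partial_yW=0$ eliminate $p_0$ and $r$, so
$$J^{(m)}=\mathbb Q[\bar x_1,\bar y_1,p_1,\dots,p_m].$$
The $m+2$ elements $\pi_j$ cut out the finite-dimensional level $N$ ring $J$ in this polynomial ring, so their Koszul complex resolves $J$. Thus (7) says that $H(Q_0)\otimes^{\mathbf L}_{J^{(m)}}J=H(Q_{m+2})$. This module is free over $J$ by Corollary 8. Tensoring further with $\mathbb Q=J/(\bar x_1,\bar y_1)$ shows that the natural map
$$K(\bar x_1,\bar y_1,p_1,\dots,p_N-1,\dots,p_m)\otimes H(Q_0)\longrightarrow H(Q_{m+2})/(\bar x_1,\bar y_1)$$
is a quasi-isomorphism.

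These maps are $R$-linear and commute with the differential of $[\![D]\!]$. Assemble them over all the graphs and tensor with $K(\bar x_2,\dots,\bar x_\ell)$. ∎

**Proof of Theorem B(1)–(3).** For $N\ge n$, Lemmas 10 and 11 give
$$\overline H_N(L)\cong H\mathbf K_N(0,0;T^{2N+1})\cong H\mathbf K_{N-1}(0,0;0)\cong\mathcal H(D),$$
compatibly with the substitution $a=q^{2N+1}$. This is the first assertion of (3), and it shows that $\mathcal H(D)$ is finite-dimensional.

A Laurent polynomial in $a,q,t$ is determined by its specializations $a=q^{2N+1}$ for all large $N$. Applying this to the Poincaré polynomials of two diagrams proves (1). Applying it to the Euler characteristic proves (2).

For the spectral sequences, give $q$ weight $1$ and $a$ weight $2m+2$, so that all variables of $R$ have positive weight. The differential of $\mathbf K_m(\xi,\eta;h)$ is that of $\mathbf K_m(0,0;0)$ plus scalar multiples of contractions of Koszul generators. These extra terms strictly lower the weight. The weight filtration is exhaustive and bounded below, so it gives a convergent spectral sequence
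$$\mathcal H(L)\Longrightarrow H\mathbf K_m(\xi,\eta;h).\tag{8}$$
Taking $\xi=\eta=0$, $h=T^{2N+1}$ and $m\ge\max(n,N)$ completes the proof of (3). ∎

## 6. The spectral sequence to HOMFLY-PT homology

Let $L$ be a knot. We use the following facts about $\mathfrak{sl}(M)$ homology, whose potential is $\sigma^{M+1}$ [KR1, Ra].

- The homology of each resolution lies in one parity and is free over $\mathbb Q[\sigma]/(\sigma^M)$ at any edge.
- At a crossing, after removing a common linear Koszul factor, the oriented smoothing and the wide edge are rank-one factorizations $(l;l'g)$ and $(ll';g)$. Here $l,l'$ are the differences between one outgoing variable and the two incoming ones. The crossing maps correspond to the projection from the quotient ring by $ll'$ to the quotient by $l$, and to multiplication by $l'$ in the other direction.
- For large $M$, reduced $\mathfrak{sl}(M)$ homology of a knot is a regrading of its reduced HOMFLY-PT homology [Ra, Theorem 1].

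The pairing of opposite legs is $(l';lg)$. There are odd morphisms in both directions between $(l;l'g)$ and $(l';lg)$ with entries $1$ and $-g$. Cancelling the entry $1$ identifies the cone of either one with the wide edge, and its canonical map to or from $(l;l'g)$ with the crossing map. This description is from [KR3].

**Lemma 12.** *Let $W^\circ=xy^2+f^\circ(x)$ have isolated critical points, where $f^\circ\in\mathbb Q[x]$ is odd of degree at most $2m+1$. Suppose $z^\circ=(\xi,\eta)\ne0$ is a rational critical point at which $W^\circ=\mathrm{const}+\sigma^{M+1}\pm\rho^2$ in formal coordinates $\sigma,\rho$ over $\mathbb Q$. Then $H\mathbf K_m(\xi,\eta;f^\circ)$ is isomorphic, as a vector space, to the reduced $\mathfrak{sl}(M)$ homology of $L$.*

*Proof.* Choose the signs of the edge variables $z_e$ according to the orientation of $L$. Let $\mathfrak m\subset R$ be the maximal ideal at which $W=W^\circ$ and every $z_e=z^\circ$. By Lemma 9 and the Jacobi relations, $\mathfrak m$ annihilates the homology in question. We may therefore complete at $\mathfrak m$.

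First specialize to $W=W^\circ$. At a crossing, the unoriented smoothing is contractible, since $z^\circ\ne0$ makes one of its Koszul entries a unit. So (2) reduces to two terms: the oriented smoothing $O$, and the cone of the map between $O$ and $B$ from (1).

The Hom spaces between $O$ and $B$ are cyclic modules, being the homology of a circle. The differentials of $O$ and $B$ have entries in $\mathfrak m$, so any morphism with a unit entry is a generator. The map from (1) has a unit entry, and any two generators differ by a unit.

In the coordinates $\sigma,\rho$, uniqueness of Koszul factorizations gives $O\cong O_\sigma\otimes O_\rho$ and $B\cong B_\sigma\otimes B_\rho$. For a quadratic potential, the polynomial $g$ above is a nonzero constant, so $B_\rho\cong\Pi O_\rho$. Tensoring this isomorphism with the morphism $(1,-g)$ for $\sigma^{M+1}$ gives another generator. The crossing complex is therefore, up to shifts, the $\mathfrak{sl}(M)$ crossing complex tensored with $O_\rho$.

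The factors $O_\rho$ glue to the Seifert circles for the potential $\pm\rho^2$, which have one-dimensional homology. Hence the completed graph homologies at $W=W^\circ$, with the maps between them, form the $\mathfrak{sl}(M)$ complex.

In particular, each graph homology lies in one parity and is free over the local Jacobi ring $\mathbb Q[\sigma]/(\sigma^M)$. These are the only properties of graph homology used in Lemma 11. Its proof, over the completed ring and with the $\pi_j$ cutting out $W=W^\circ$, now identifies $H\mathbf K_m(\xi,\eta;f^\circ)$ with reduced $\mathfrak{sl}(M)$ homology. ∎

**Proof of Theorem B(4).** Take $f^\circ=x(x^2-1)^m$ and $z^\circ=(1,0)$. Then $W^\circ=\sigma^m+\rho^2$, with $\sigma=x^{1/m}(x^2-1)$ and $\rho=x^{1/2}y$. By Lemma 10,
$$H\mathbf K_m(1,0;0)\cong H\mathbf K_m(1,0;f^\circ).$$
By Lemma 12 this is reduced $\mathfrak{sl}(m-1)$ homology, which for large $m$ is reduced HOMFLY-PT homology. So (8) gives the required spectral sequence. Its first differential has degree $q^{-2}t$.

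Next take $f^\circ=-x$ and $z^\circ=(0,1)$. Then $W^\circ=x(y^2-1)=\sigma^2-\rho^2$ in suitable coordinates. The complex $\mathbf K_m$ does not depend on the linear coefficient of $h$. So Lemma 12 identifies $H\mathbf K_m(0,1;0)$ with $\mathfrak{sl}(1)$ homology, which is one-dimensional. The corresponding spectral sequence (8) has first differential of degree $a^{-1}qt$. ∎
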